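\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Spec}{{\mathrm{Spec}}\,}
\newcommand{\Spf}{{\mathrm{Spf}}\,}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}{\widehat}
\newcommand{\et}{{\mathrm{et}}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ext}{{\mathrm{Ext}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
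\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}
\title{A note on the relative form of de Jong's conjecture for convergent isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f: Y \to X$ be a surjective morphism of connected projective smooth
varieties over an algebraically closed field of characteristic $p>0$.
We prove that, if $f$ induces an isomorphism of \'etale fundamental groups,
then $f^*$ is an equivalence between the categories of convergent isocrystals.
No lifting to characteristic zero, stability condition or Frobenius structure
is assumed. The case where $X$ is a point is de Jong's conjecture.
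We also prove that an isocrystal on $Y$ is trivial as soon as it becomes trivial
on a projective smooth $T \to Y$ whose fundamental group normally generates
that of $Y$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $f: Y \lra X$ be a morphism of connected projective smooth complex
varieties. By the work of Malcev \cite{malcev} and Grothendieck
\cite{grothendieck}, if $f$ induces an isomorphism
$\pi_1^{\et}(Y) \cong \pi_1^{\et}(X)$, then $f^*$ is an equivalence between
the categories of vector bundles with integrable connection. Taking for $X$ a
point, one finds that a variety without non-trivial finite \'etale coverings
carries only trivial connections.

In characteristic $p>0$, connections have two natural substitutes.
The first is stratified bundles. For them the absolute statement is a
theorem of Esnault and Mehta \cite{em}, and the relative statement was proved
by Sun and Zhang \cite{sz} for surjective $f$. The second is isocrystals,
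for which the absolute statement reads as follows.

\begin{conj}[de Jong]\label{conj}
Let $Y$ be a connected projective smooth variety over an algebraically closed
field of characteristic $p>0$. If $\pi_1^{\et}(Y)=1$, then all convergent
isocrystals on $Y$ are trivial.
\end{conj}

Shiho \cite{shiho} proved this when $Y$ lifts to characteristic zero and the
isocrystal has lattices of arbitrarily high level which satisfy
(semi)stability conditions modulo the uniformizer. Esnault and Shiho
\cite{es1}, \cite{es2} treated, without a lifting, isocrystals of rank one,
Gauss--Manin isocrystals, and varieties with $\mu_{\max}(\Omega^1_Y)\leq 0$.
For $F$-isocrystals over a finite field, the assertion follows from the
existence of $\ell$-adic companions, due to Abe \cite{abe}, Abe--Esnault
\cite{ae} and Kedlaya \cite{ke1}.

The subject of this paper is the relative statement, in which the fundamental
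groups are arbitrary. We prove that {\it a surjective morphism of connected
projective smooth varieties which induces an isomorphism on $\pi_1^{\et}$
induces an equivalence on convergent isocrystals} (Theorem \ref{thm:1}).
This contains Conjecture \ref{conj}, hence the theorems of \cite{shiho}.
It cannot be obtained by applying the conjecture to the fibers of $f$: these may be
singular or have large fundamental groups, and $f$ may also be a ramified
finite covering. For a morphism $T \lra Y$ which need not be
surjective, we prove that if $\pi_1^{\et}(T)$ normally generates
$\pi_1^{\et}(Y)$, then $T$ detects the triviality of isocrystals on $Y$
(Theorem \ref{thm:2}). Both theorems come from a general principle
(Theorem \ref{thm:3}), which reduces questions of this kind to
extensions of $F$-isocrystals over finite fields.

Grothendieck's theorem does not require $f$ to be surjective, and we have not
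been able to remove this assumption. The main obstacle is that the theory of
companions compares the dimensions of $p$-adic and $\ell$-adic cohomology
groups, but not the ranks of the maps $f^*$ between them. For surjective $f$
these maps are injective.

Here is an outline of the proof. After specializing to a finite field, we
restrict isocrystals to a curve $C \subset Y$. Frobenius pullback acts on
an open part of the rigid analytic moduli space of connections on a lift of $C$,
and modulo $p$ it raises the determinant line bundle to the $q$-th power.
Using traces of compact operators, we deduce that every non-empty invariant
closed analytic subset contains a periodic point. We then show that the
isocrystals coming from $Y$ form a closed analytic subset, although $Y$ need not
lift. Thus, if there were a counterexample, there would be one
infinitesimally close to an extension of $F$-isocrystals, and companions
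exclude this.

The idea of letting Frobenius act on the moduli space of connections is due to
Deligne \cite{deligne2}; see also Esnault--Groechenig \cite{eg}.
Abe and Yu \cite{ay} construct this action as a morphism of rigid spaces for
liftable varieties, and express the number of its fixed points by a Lefschetz
formula. On a curve our map is theirs, and, like them, we take the
quotient on the Raynaud generic fiber. We include the construction because
we need its effect on line bundles. Proposition \ref{prop:periodic} is a
rigid analytic counterpart of the existence of periodic points for polarized
endomorphisms \cite{fakhruddin}. Its proof borrows from the Woods Hole trace
formula and from Hochster's canonical elements \cite{hochster}.
Langton's method was applied to crystals in \cite{es1}, and the proof of
Proposition \ref{prop:lef} adapts Bogomolov's proof of his restriction theorem
\cite[\S 7.3]{hl}.

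\section{Preliminaries and statement of results}

We fix two distinct primes $p, \ell$ and an isomorphism
$\ol{\Q}_p \cong \ol{\Q}_{\ell}$. The letter $k$ denotes an algebraically
closed field of characteristic $p$, and $K$ a finite extension of $W(k)[1/p]$.

We begin with families of crystals. Let $\Lambda$ be either $W(k)$ or the ring
of a smooth affine $p$-adic formal scheme over $\Z_p$, for instance $W(\F_q)$.
Let $Y$ be projective and smooth over $\Lambda/p$, with geometrically connected
fibers of dimension $d$, and fix an ample line bundle $\cO_Y(1)$.
A {\it chart} is a smooth formal lift over $\Lambda$ of an affine open subset
of $Y$, with invertible \'etale coordinates $t_1, \dots, t_d$. We put
$$ \theta_i := t_i \frac{\partial}{\partial t_i}, \qquad
\psi_i := \theta_i^p - \theta_i. $$
If $R$ is a $\Lambda$-algebra in which $p$ is nilpotent, a {\it crystal over
$R$} is a finitely presented crystal on $Y_{R/p}$ relative to $R$.
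It amounts to a finitely presented module with integrable connection on the
base change to $R$ of each chart, on which the $\psi_i$ act nilpotently. These
modules are glued by Taylor series \cite[6.6]{bo}. Modulo $p$ the $\psi_i$
are linear, and they are the components of the $p$-curvature. We call a crystal
{\it flat} if these modules are $R$-flat. A crystal over a noetherian adic ring
is a compatible system of crystals over its discrete quotients.
In Propositions \ref{prop:langton}(1) and \ref{prop:lef} only, we also allow
logarithmic poles along a smooth divisor $H$. Then $t_1$ may be an equation of
$H$ \cite[6.2]{kato}.

We use two standard facts. First, let $\cV, \cV'$ be flat crystals over a
noetherian $R$. They are perfect complexes on each chart, and the crystalline
cohomology of $R{\mathcal H}om(\cV,\cV')$ is a perfect complex of $R$-modules
compatible with base change. (Modulo $p$ it is the de Rham cohomology of a perfect
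complex on a projective smooth scheme.) The same holds for derived pullbacks to
other projective smooth schemes. In particular, when $p$ is nilpotent in $R$,
the functors $M \mapsto \Ext^i(\cV,\cV' \otimes_R M)$ commute with products.
Second, consider flat liftings of $\cV$ to a square-zero extension of $R$ by $M$.
Their obstruction, isomorphism classes and automorphisms are governed by
$\Ext^i(\cV, \cV \otimes_R M)$ for $i=2,1,0$. This is the usual deformation theory
of modules over a flat sheaf of rings, applied to the ring of differential
operators on the PD-envelope of $Y$ in a projective space.

Let $O$ be a complete discrete valuation ring over $\Lambda$ with uniformizer
$\varpi$, fraction field $L$ and perfect residue field $\kappa$ of
characteristic $p$. We allow $p=0$ in $O$. Consider the category of crystals
over $O$ with $\varpi$ inverted. A {\it lattice} of an object $\cE$ is a flat
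crystal $\cV$ representing it. The class of $\cV/\varpi\cV$ in
$K_0(Y_{\kappa})$ depends only on $\cE$ and is additive. So $\cE$ has Chern
classes and, if its rank is positive, a reduced Hilbert polynomial $p_{\cE}$.
A torsion free $\cE$ is {\it semistable} if $p_{\cE'} \leq p_{\cE}$ for all
subobjects $\cE' \neq 0$. Likewise, semistability of a sheaf with connection on
$Y_{\kappa}$ means Gieseker semistability with respect to subsheaves stable
under the connection. We need the following results on torsion free sheaves
$E$ of a given rank $r$ on $Y_{\kappa}$.

\begin{enumerate}
\item[(S1)] If $E$ underlies a semistable (logarithmic) connection, then
$\mu_{\max}(E)-\mu_{\min}(E)$ is bounded independently of $E$
(\cite[Lemma 3.3]{simpson}, \cite{al2}).
\item[(S2)] The $E$ with given Hilbert polynomial and bounded $\mu_{\max}$ form
a bounded family \cite[\S 4]{al1}.
\item[(S3)] If $d \geq 2$ and $\mu_{\max}(E)-\mu_{\min}(E)$ is bounded, then
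$\Delta(E) := (c_1^2-2r\,{\rm ch}_2)(E)\cdot\cO_Y(1)^{d-2}$ is bounded below
\cite[Corollary 2.5, Theorem 5.1]{al1}.
\end{enumerate}

When $L$ has characteristic zero and there are no poles, the objects are called
{\it isocrystals}. They are locally free, and their fiber at a point is an exact
faithful functor. Convergent isocrystals form a full subcategory
\cite[0.7.2]{ogus2}. An isocrystal is {\it trivial} if it is a direct sum of
copies of the structure isocrystal. By a theorem of Bhatt
\cite[Theorem 5.6 and its corollary]{bhatt}, the crystalline Chern classes of
the reduction of a $p$-torsion free coherent crystal vanish. By Riemann--Roch,
every non-zero isocrystal therefore has reduced Hilbert polynomial
$p_{\cO_Y}$. In particular, {\it every isocrystal is semistable}.

To get rid of automorphisms, we fix a $\Lambda$-point $x$ of a chart.
A {\it pair} of rank $r$ over $R$ is a flat crystal $\cV$ of rank $r$ with a
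linear map $\varphi: x^*\cV \lra R^r$. A pair $(E,\varphi)$ over a perfect field
of characteristic $p$ is {\it stable} if $E$ is semistable and $\varphi$ kills
no non-zero subobject $B$ with $p_B=p_E$. The following is a variant of
Langton's theorem \cite{langton}.

\begin{prop}\label{prop:langton}
Let $\cE$ be a semistable object of rank $r>0$ over $O$. \\
$(1)$ It has a lattice with semistable reduction. \\
$(2)$ Let $\varphi: x^*\cE \lra L^r$ be a linear map which kills no non-zero
subobject $\cE'$ with $p_{\cE'}=p_{\cE}$. Then there is exactly one lattice
$\cV \subset \cE$ such that $\varphi(x^*\cV) \subseteq O^r$ and the
reduction of $(\cV,\varphi)$ is stable.
\end{prop}

\begin{proof}
Consider lattices $\cV_0 \supseteq \cV_1 \supseteq \cdots$ with reductions
$E_j$, where $\cV_{j+1}$ is the inverse image of a subobject
$B_j \subseteq E_j$. There are exact sequences
\begin{equation}\label{eq:langton}
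0 \lra E_j/B_j \overset{\varpi}{\lra} E_{j+1} \lra B_j \lra 0.
\end{equation}
Suppose that all the induced maps $B_{j+1} \lra B_j$ are isomorphisms. Then so
are the maps $\varpi: \cV_j/\cV_{j+1} \lra \cV_{j+1}/\cV_{j+2}$. Hence
$\cV_0/\cV_j$ is flat over $O/\varpi^j$, and these quotients define a flat
quotient of $\cV_0$. Its kernel $\cW$ satisfies
\begin{equation}\label{eq:limit}
\cW \subseteq \bigcap_j \cV_j, \qquad \cW/\varpi\cW = B_0.
\end{equation}

(1) Let $\cV_0$ be the intersection of $\cE$ with the reflexive hull of some
lattice. Then $E_0$ is torsion free. As long as $E_j$ is not semistable, let
$B_j$ be its maximal destabilizing subobject. By \eqref{eq:langton},
$E_{j+1}$ is torsion free and $p_{B_{j+1}} \leq p_{B_j}$, with equality only if
$B_{j+1} \lra B_j$ is injective. By (S1) and (S2) the $E_j$ form a bounded
family. So do the $B_j$, by Grothendieck's lemma \cite[1.7.9]{hl}.
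If the process did not stop, $B_{j+1} \lra B_j$ would thus be an isomorphism
for $j \gg 0$. After renumbering, \eqref{eq:limit} would contradict the
semistability of $\cE$.

(2) Start with a lattice $\cV_0$ as in (1) on which $\varphi$ is integral.
Let $B_j$ be the sum of all subobjects of $E_j$ with reduced Hilbert polynomial
$p_{\cE}$ which are killed by $\varpi^{-j}\varphi$. Then $E_{j+1}$ is
semistable and $\varpi^{-j-1}\varphi$ is integral on $\cV_{j+1}$.
The map $B_{j+1} \lra B_j$ is injective by the maximality of $B_j$, so it is an
isomorphism for $j \gg 0$. The resulting $\cW$ is killed by $\varphi$, hence is
zero. So $B_j=0$ for some $j$, and $\varpi^{-j}\cV_j$ is the required lattice.

If $\cV,\cV'$ are two such lattices, let $j$ be minimal with
$\varpi^j\cV \subseteq \cV'$. The image of $\varpi^j\cV$ in $\cV'/\varpi\cV'$
is non-zero and has reduced Hilbert polynomial $p_{\cE}$. If $j>0$ it is
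killed by $\varphi$. So $\cV \subseteq \cV'$, and we conclude by symmetry.
\end{proof}

Suppose now that $\Lambda=W(\F_q)$, and let $F: Y \lra Y$ be the $q$-th power
Frobenius. In this situation $O$ is always finite over $W(\F_q)$ and we enlarge
it freely, so that isocrystals have coefficients in $\ol{\Q}_p$.
The functor $F^*$ is $\ol{\Q}_p$-linear.

\begin{lem}\label{lem:ff}
The functor $F^*$ is fully faithful on isocrystals.
\end{lem}

\begin{proof}
On a chart, lift $F$ by $t_i \mapsto t_i^q$. Then
$F^*\cE=\bigoplus_{0 \leq I_i<q} t^I \otimes \cE$, and $\theta_i$ acts on the
$I$-th summand as $I_i+q\theta_i$. This is invertible if $I_i \neq 0$, since
$\theta_i$ preserves a lattice. So $\cE$ and $F^*\cE$ have the same horizontal
sections. Apply this to internal Hom.
\end{proof}

\begin{defn}
An isocrystal on $Y/\F_q$ is arithmetic if each of its irreducible constituents
$\cG$ satisfies $F^{n*}\cG \cong \cG$ for some $n \geq 1$.
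\end{defn}

By Dwork's trick such a $\cG$ is convergent, so it underlies a convergent
$F$-isocrystal on $Y_{\F_{q^n}}$. The next definition, in which $\Lambda$ is
general again, covers both triviality and the existence of a descent datum.

\begin{defn}
A test $\tau$ on $Y$ consists of a projective smooth $Z$ over $\Lambda/p$, two
morphisms $a,b: Z \lra Y$, a section $z_0$ of $Z$ with $a(z_0)=b(z_0)$, and
finitely many pairs of sections $(z_i,z'_i)$ with $a(z_i)=a(z'_i)$ and
$b(z_i)=b(z'_i)$. We require that the geometric fibers of $Z$ become connected
when each $z_i$ is identified with $z'_i$. An isocrystal $\cE$ passes $\tau$ if
there is a morphism $u: a^*\cE \lra b^*\cE$ with $u(z_0)=\id$ and
$u(z_i)=u(z'_i)$ for all $i$.
\end{defn}

A morphism $u$ with $u(z_i)=u(z_i')$ for all $i$ is determined by $u(z_0)$.
So the $u$ of the definition commutes with all endomorphisms of $\cE$.
If $Z$ is connected and $b$ is constant, $\cE$ passes $\tau$ exactly when
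$a^*\cE$ is trivial (we take no pairs). Over $\F_q$, Lemma \ref{lem:ff}
shows that $\cE$ passes $\tau$ if and only if $F^*\cE$ does.

\begin{lem}\label{lem:closed}
Let $\cV$ be a flat crystal over a $p$-adically complete noetherian
$\Lambda$-algebra $R$, and let $\tau$ be a test. There is an ideal
$J \subseteq R[1/p]$ such that, for every $p$-adically complete noetherian
$R$-algebra $R'$, the family $\cV_{R'}[1/p]$ passes $\tau$ if and only if
$JR'[1/p]=0$.
\end{lem}

\begin{proof}
Put $A=R[1/p]$ and $\cE=\cV[1/p]$, which is locally free. The cohomology of
${\mathcal H}om(a^*\cE,b^*\cE)$ is computed, compatibly with base change, by a
complex of finite projective $A$-modules in degrees $\geq 0$. Hence, after any
base change to $A'=R'[1/p]$, the morphisms $u$ with $u(z_i)=u(z'_i)$ form the
module $\Hom_A(N,A')$, for a fixed finite $A$-module $N$. Evaluation at $z_0$
corresponds to a map ${\rm End}(\cE_{a(z_0)})^{\vee} \lra N$. This map is
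surjective, because evaluation is injective over the residue field of each
maximal ideal. Take for $J$ the image of its kernel under evaluation at $\id$.
\end{proof}

We can now state our main result.

\begin{thm}\label{thm:1}
Let $f: Y \lra X$ be a surjective morphism of connected projective smooth
varieties over $k$. If $\pi_1^{\et}(Y) \lra \pi_1^{\et}(X)$ is an isomorphism,
then $f^*$ is an equivalence from the category of convergent isocrystals on
$X/K$ to that on $Y/K$.
\end{thm}

\begin{cor}\label{cor:1}
Let $f: Y \lra X$ be a surjective morphism of connected projective smooth
varieties over $k$ such that $\pi_1^{\et}(Y) \lra \pi_1^{\et}(X)$ has finite
kernel. Then there is a finite \'etale covering $Y' \lra Y$ on which every
convergent isocrystal on $Y$ becomes a direct summand of the pullback of a
convergent isocrystal on $X$.
\end{cor}

\begin{proof}
Let $Y'$ correspond to an open subgroup meeting the kernel trivially. As $f$ is
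surjective, the image of this subgroup in $\pi_1^{\et}(X)$ is open, and it defines
a covering $\pi: X' \lra X$. Theorem \ref{thm:1} applies to $Y' \lra X'$, and
any $\cE'$ on $X'$ is a direct summand of $\pi^*\pi_*\cE'$.
\end{proof}

For example, the corollary applies to the Albanese morphism when it is
surjective and $\pi_1^{\et}(Y)$ is abelian. For morphisms which are not assumed
surjective we have the following.

\begin{thm}\label{thm:2}
Let $g_j: T_j \lra Y$ be finitely many morphisms of connected projective smooth
varieties over $k$. Suppose that the images of the $\pi_1^{\et}(T_j)$ generate
$\pi_1^{\et}(Y)$ as a closed normal subgroup. Then an isocrystal $\cE$ on $Y/K$,
convergent or not, is trivial if all the $g_j^*\cE$ are trivial.
\end{thm}

Conjecture \ref{conj} is the case $X=\Spec k$ of Theorem \ref{thm:1}, and also
follows from Theorem \ref{thm:2} with $T_1=\Spec k$. We deduce both theorems from
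the next one, which involves no hypothesis on fundamental groups.

\begin{thm}\label{thm:3}
Let $Y$ be projective, smooth and geometrically connected over $\F_q$, and let
$\tau_1,\dots,\tau_s,\tau$ be tests on $Y$ $(s \geq 0)$. Suppose that every
arithmetic isocrystal which passes $\tau_1,\dots,\tau_s$ also passes $\tau$.
Then the same is true for every isocrystal.
\end{thm}

\section{Proofs}

Points of a rigid space will mean classical points. The interior
${\rm Int}(N)$ of a rigid space $N$ is that of the associated Berkovich space,
relative to the base field. The source of all Frobenius structures in this
paper is the following proposition.

\begin{prop}\label{prop:periodic}
Let $O$ be finite over $\Z_p$. Let $\cN$ be a flat formal scheme of finite type
over $O$ whose special fiber is projective over an affine scheme of finite type,
and let $\cL$ be a line bundle on $\cN$ with ample reduction $\ol{\cL}$.
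Let $\V$ be an endomorphism of the generic fiber $N \neq \emptyset$, and let
$q \geq 2$ be an integer. Assume that \\
$(1)$ $\V(N) \subseteq {\rm Int}(N)$, \\
$(2)$ for each $n \geq 1$, $\V^{n*}\cL$ extends to a line bundle $\cL_n$ on
$\cN$ with reduction $\ol{\cL}^{q^n}$. \\
Then $\V$ has a periodic point.
\end{prop}

\begin{proof}
Replacing $\cL$ by a power, we may assume that $\ol{\cL}^j$ has no higher
cohomology for all $j \geq 1$, and that sections of $\ol{\cL}$ define an
immersion into a projective space. A line bundle on $\cN$ with reduction
$\ol{\cL}^j$, $j \geq 1$, then has no higher cohomology on $N$, and sections of
its reduction lift. In particular, there are generating sections $x_1,\dots,x_m$ of
$\cL$ which separate the geometric points of $N$. We will use the following
consequence of the exactness of the Koszul complex.
\begin{enumerate}
\item[($*$)] If $y_1,\dots,y_t$ generate a line bundle $\cA$ on $N$, and
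$\cB$ is a line bundle such that $\cB \otimes \cA^{-i}$ has no higher cohomology for
$1 \leq i \leq t$, then $H^0(\cB)=\sum_a y_aH^0(\cB \otimes \cA^{-1})$.
\end{enumerate}

First we define traces. The cohomology of a line bundle $\cA$ on $N$ is
computed by the \v{C}ech complex of a finite affinoid covering, which is a
bounded complex of Banach spaces. Refinement maps are continuous homotopy
equivalences, because closed subspaces of Banach spaces over $L$ have
complements. Let $\ol{H}^i(\cA)$ be the Hausdorff quotient of $H^i(N,\cA)$.
A map $s: \V^{n*}\cA \lra \cB$, with $n \geq 1$, induces a map $s\V^{n*}$ on
cohomology. We claim that it comes from a compact map of complexes. By (1), there are
finitely many affinoids $U'_{\alpha} \Subset U_{\alpha} \subseteq N$ such that the
$U'_{\alpha}$ cover $\V^n(N)$. Complete the $U_{\alpha}$ to a covering of $N$.
The map then factors through restriction to the \v{C}ech complex of the
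$U'_{\alpha}$, which is compact. This proves the claim.

We can thus apply Serre's theory \cite{serre} to a compact endomorphism $u$ of
such a complex. It has a trace on each $\ol{H}^i$. The complex is the direct sum of a
finite-dimensional complex on which $1-u$ is nilpotent and a complex on which
$1-u$ is invertible. Hence $1-u$ is bijective on $H^i$ if it is bijective on
$\ol{H}^i$. This is the case when all $u^l$, $l \geq 1$, have trace zero on
$\ol{H}^i$, for then the Fredholm determinant is $1$.

Now suppose that there is no periodic point. We show that
\begin{equation}\label{eq:trace}
{\rm Tr}\bigl(s\V^{n*} \,|\, \ol{H}^i(\cL^{-j})\bigr)=0
\quad \text{for all } i \geq 0,\ n \geq 1,\ j>3m^2,\
s \in H^0(N,\cL_n^j \otimes \cL^{-j}).
\end{equation}
As $\V^n$ has no fixed point, the sections
$y_{ab}=x_a\V^{n*}(x_b)-x_b\V^{n*}(x_a)$ generate $\cL \otimes \cL_n$.
For $l \leq m^2$ we have $q^n(j-l)-(j+l) \geq j-3l \geq 1$. So by ($*$) we
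may assume that $s=ty_{ab}$ for some section $t$. The operator
$tx_a\V^{n*}(x_b)\V^{n*}$ is the composite
$$ \ol{H}^i(\cL^{-j}) \xrightarrow{\ x_b\ } \ol{H}^i(\cL^{1-j})
\xrightarrow{\ tx_a\V^{n*}\ } \ol{H}^i(\cL^{-j}). $$
The second map is compact. So the trace equals that of the composite in the
other order, namely $tx_ax_b\V^{n*}$. This is symmetric in $a$ and $b$,
and \eqref{eq:trace} follows.

Fix $j>3m^2$ and $n$ with $q^n>m$. By ($*$) we can write
$\V^{n*}(x_a^j)=\sum_b s_{ab}x_b^j$. Consider the exact Koszul complex of the
$x_a^j$,
$$ 0 \lra \cK_m \lra \cdots \lra \cK_1 \lra \cO_N \lra 0, \qquad
\cK_l=\textstyle\bigwedge^l\bigl((\cL^{-j})^{\oplus m}\bigr). $$
The exterior powers of the matrix $(s_{ab})$ define a map of complexes
$\V^{n*}\cK_{\bullet} \lra \cK_{\bullet}$ which is the identity on $\cO_N$.
Let $u$ denote the induced operators on cohomology. For $l \geq 1$, each power
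of $u$ acts on $\ol{H}^i(\cK_l)$ by a matrix of operators of the form
appearing in \eqref{eq:trace}, and so has trace zero. Hence $1-u$ is bijective on
$H^i(N,\cK_l)$ for all $i$ and all $l \geq 1$. By exactness and the five lemma,
it is bijective on $H^0(N,\cO_N)$. This is absurd, since $u(1)=1$.
\end{proof}

We apply this to a projective smooth geometrically connected curve $C$ over
$\F_q$ with a rational point. We first need to compare the $p$-curvatures of
different lattices. Fix $r \geq 1$ and put $\delta=|p|^{1/r}$. Fix a chart
of $C$, with its operator $\psi$. For an isocrystal $\cE$ of rank $r$, let
$\cE_{\rm gen}$ be its fiber over the completion of the function field of the
chart for the Gauss norm. Let $|\psi|_{\cE}$ be the spectral norm of $\psi$ on
$\cE_{\rm gen}$. It depends only on the semisimplification of $\cE$.

\begin{lem}\label{lem:spectral}
Choose a lattice in $\cE_{\rm gen}$ stable under the connection, and a linear
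endomorphism $\Psi$ of it which is congruent to $\psi$ modulo $p$. If
$\rho(\Psi)$ is the largest absolute value of an eigenvalue of $\Psi$, then
$\max(\rho(\Psi),\delta)=\max(|\psi|_{\cE},\delta)$.
\end{lem}

\begin{proof}
Let $\rho$ be the left hand side, let $|\cdot|$ be the lattice norm, and put
$\|v\|=\max_{0 \leq i<r}\rho^{-i}|\Psi^iv|$. Then $\|\Psi\| \leq \rho$ by
Cayley--Hamilton, and $|v| \leq \|v\| \leq \rho^{1-r}|v|$. So
$\|\psi-\Psi\| \leq |p|\rho^{1-r} \leq \rho$, which gives $\|\psi\| \leq \rho$.
If $\rho>\delta$, then $\|\psi-\Psi\|<\rho$. In that case
$\|\psi^n-\Psi^n\|<\rho^n=\|\Psi^n\|$ for all $n$, whence $|\psi|_{\cE}=\rho$.
\end{proof}

Take $O$ finite over $W(\F_q)$ with ramification index $>r$, so that
$\delta<|\varpi|$ and $p \in \varpi^2O$. Lift $C$ and its rational point to a
curve $\cC$ over $O$ with a section $c$. Let $M$ be the reduced coarse moduli
space of connections of rank $r$ on $\cC_L$. Its geometric points are the
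semisimple connections. An isocrystal $\cE$ of rank $r$ on $C$ defines a point
$[\cE]$ of $M$.

\begin{prop}\label{prop:curve}
There are a quasi-compact admissible open subset $M' \subseteq M^{\an}$, an
endomorphism $\V$ of $M'$ and a constant $\epsilon<1$ with the following
properties. \\
$(1)$ Every point of $M'$ is of the form $[\cE]$ with
$|\psi|_{\cE} \leq \epsilon$. \\
$(2)$ For every $\cE$ of rank $r$ we have $[F^*\cE] \in M'$. If $[\cE] \in M'$,
then $\V[\cE]=[F^*\cE]$. \\
$(3)$ Every non-empty closed analytic subset $N \subseteq M'$ with
$\V(N) \subseteq N$ contains a periodic point.
\end{prop}

\begin{proof}
By \cite{simpson} and \cite[Theorem 1.1]{al2}, the moduli space of semistable
connections of rank $r$ and degree $0$ on $\cC/O$ is the GIT quotient by a group
$G=SL_e$ of a scheme parametrizing such connections together with a basis of
the sections of a large twist. Let $Q$ be the reduced closure of the generic
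fiber of this scheme, $\cV$ the universal connection, and $\cM=Q/\!/G$.
Thus $\cM_L=M$. (For invariant theory over a base see \cite{seshadri}.) Put
$$ \lambda(\cV)=\det R\Gamma(\cC,\cV)^{-1} \otimes (\det \cV_c)^{1-g}, $$
where $g$ is the genus. The GIT polarization is $\det R\Gamma(\cV(l'c))$, where
$l' \gg l$ and $\det R\Gamma(\cV(lc))$ is trivialized by the basis. Since
$\det R\Gamma(\cV(ic)) \cong \det R\Gamma(\cV) \otimes (\det \cV_c)^i$, the
polarization and $\lambda(\cV)$ have a common positive power. So a power of
$\lambda(\cV)$ descends to an ample line bundle on $\cM$.

{\it The space $M'$.}
The characteristic polynomial of the $p$-curvature has its coefficients in
fixed finite-dimensional $\F_q$-vector spaces. Their coordinates are invariant
functions on $Q/p$, so suitable powers of them are functions $h_1,\dots,h_m$ on
$\cM/p$. The subscheme $\cM_0=\{\varpi=h_1=\dots=h_m=0\}$ is proper. Indeed,
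consider a connection with nilpotent $p$-curvature over a discretely valued field of
characteristic $p$. The $\theta_i$ satisfy monic equations, so any coherent model
generates a coherent model stable under the connection. Now Proposition
\ref{prop:langton}(1) gives the valuative criterion.

Over an affine open subset of $\cM$, lift the $h_i$, write $\Spec A$ for the
inverse image in $Q$, and put $A'=A[h_1/\varpi,\dots,h_m/\varpi] \subseteq A[1/p]$.
The $p$-adic completions of the rings $A'$ and $A'^G$ glue to formal schemes
$Q'$ and $\cM'$. Since $p \in \varpi^2O$, the $h_i/\varpi$ are globally defined
modulo $\varpi$. They make the special fiber of $\cM'$ finite over
$\cM_0 \times {\mathbb A}^m$. Let $M'=\{|h_i| \leq |\varpi|\}$ be the generic
fiber of $\cM'$. As $\cM_0$ is proper, $\{|h_i|<|\varpi|\}$ lies in
${\rm Int}(M')$.

Integral points of a GIT quotient lift to the semistable locus after a finite
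extension. So every point of $M'$ comes from a point of $Q'$. On $Q'$ the
$p$-curvature is nilpotent, that is, $\cV$ is a crystal. Now (1) follows from
Lemma \ref{lem:spectral}. For any $\cE$, the Frobenius pullback of a lattice has
zero $p$-curvature, so $|\psi|_{F^*\cE} \leq |p|$. Apply Lemma
\ref{lem:spectral} to a lattice of $F^*\cE$ with semistable reduction. We get
\begin{equation}\label{eq:inner}
[F^*\cE] \in \{|h_i| \leq \delta\} \subseteq {\rm Int}(M').
\end{equation}

{\it Descent from $Q'$ to $\cM'$.}
By van der Kallen's theorem \cite[\S 10]{vdk}, each $H^i(G,A')$ is a finite
$A'^G$-module. For $i=1,2$ it vanishes after inverting $p$, so it is killed by
some $p^{\nu}$. We choose one $\nu$ for a finite affine covering of $\cM$.
Let $\wh{C}^{\bullet}$ be the $p$-adic completion of the Hochschild complex of
$A'$. It follows that $H^0(\wh{C}^{\bullet})$ is the completion of $A'^G$, and that
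$p^{\nu}H^1(\wh{C}^{\bullet})=0$. The first statement says that invariant
functions on $Q'$ descend to $\cM'$.

Next let $\cA$ be an equivariant line bundle on $Q'$ with an invariant
trivialization modulo $p$. A local lift of the trivialization gives a
multiplicative cocycle $\gamma \in 1+p\wh{C}^1$. Then $p^{-2}\log\gamma^p$ is
an additive cocycle, so $\gamma^{p^{\nu+1}}$ is the coboundary of $\exp(p^2w)$
for some $w \in \wh{C}^0$. Thus $\cA^{p^{\nu+1}}$ has local invariant
trivializations which agree modulo $p$. Therefore {\it $\cA^{p^{\nu+1}}$ descends to a
line bundle on $\cM'$ with trivial reduction}.

{\it Frobenius and $\lambda$.}
Let $a$ be the order of ${\rm Pic}^0(C)(\F_q)$. Comparing ranks and Euler
characteristics, we see that the class
$$ [F^n_*\cO_C]-q^n[\cO_C]-(1-q^n)(1-g)[\cO_c] \in K_0(C) $$
is killed by $a$. Modulo $p$ we have
$R\Gamma(F^{n*}\cV)=R\Gamma(\cV \otimes F^n_*\cO_C)$ and
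$(F^{n*}\cV)_c=\cV_c$. So the additivity of the determinant gives an
equivariant isomorphism
$\lambda(F^{n*}\cV)^a \cong \lambda(\cV)^{aq^n}$ modulo $p$.
Consequently there is $b \geq 1$, independent of $n$, with the following
properties. The bundle $\lambda(\cV)^b$ descends to a very ample $\cL$ on $\cM$,
and $\lambda(F^{n*}\cV)^b$ descends to a line bundle $\cL_n$ on $\cM'$ with the
same reduction as $\cL^{q^n}$.

The family $F^{n*}\cV$ defines a morphism from the generic fiber of $Q'$ to
$M^{\an}$. Sections of $\cL$ which embed $M$ pull back to invariant generating
sections of $\lambda(F^{n*}\cV)^b[1/p]$, and these descend to $\cL_n[1/p]$.
They define a morphism $\V_n: M' \lra M^{\an}$ with
$\V_n[\cE]=[F^{n*}\cE]$ and $\V_n^*\cL \cong \cL_n|_{M'}$. By \eqref{eq:inner},
$\V:=\V_1$ maps $M'$ into its interior, and $\V_n=\V^n$ because $M'$ is reduced.
This proves (2). For (3), apply Proposition \ref{prop:periodic} to the flat
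closure of $N$ in $\cM'$.
\end{proof}

To pass from curves to higher dimension we need a moduli space of crystals on
$Y$. We construct it without lifting $Y$. Let $\Lambda$ be formally smooth of
finite type over $\Z_p$, as in Section 1. For a $\Lambda$-algebra $R$ in which $p$
is nilpotent, let $P(R)$ be the set of isomorphism classes of pairs over $R$
whose geometric fibers are stable with Hilbert polynomial $r\chi(\cO_Y(m))$.

\begin{prop}\label{prop:moduli}
The functor $P$ is represented by a noetherian formal scheme, formally of finite
type over $\Lambda$, whose reduced subscheme is proper over $\Lambda/p$.
An ideal of definition is generated by $p$ and the coordinates of the
coefficients of the characteristic polynomial of the $p$-curvature.
\end{prop}

The $i$-th coefficient is a section of the Frobenius pullback of
${\rm Sym}^i\Omega^1_Y$. It is first defined where the sheaf is locally free, and
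extends because the complement has codimension $\geq 2$ in each fiber.

\begin{proof}
For a stable pair over a field, an endomorphism $v$ with $\varphi v=0$ is zero,
since its image is killed by $\varphi$. By Nakayama's lemma the same holds in
families. So pairs have no automorphisms, and $P$ is a sheaf.

We first work modulo $p$ and drop the nilpotence of the $p$-curvature.
Let $Q$ be the parameter scheme of semistable connections $E$ on $Y$ with a
basis of $H^0(E(l))$, as in \cite{simpson}, \cite{al2}. It carries an action of
$GL_e$, and it is affine over its good quotient. Let $\widetilde{Q}$ be the affine
$Q$-scheme of all maps $\varphi$. The stable pairs form an open subset of
$\widetilde{Q}$, by the properness of Quot schemes. The group $GL_e$ acts freely on
it, and the quotient is an algebraic space $P_1$ of finite type. Let
$P_0 \subseteq P_1$ be the reduced locus where the $p$-curvature is nilpotent.
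Then $P/p$ is the completion of $P_1$ along $P_0$. Proposition
\ref{prop:langton}(2) gives the valuative criterion, so $P_0$ is proper.

We check that $P_0$ is a scheme. Suppose that a non-trivial one-parameter
subgroup of $SL_e$ has a limit at $(E,\varphi) \in \widetilde{Q}$. It defines a
filtration of $E$ with semistable associated graded, so all steps of the filtration have
reduced Hilbert polynomial $p_E$. The weights sum to zero, and the existence of a limit
for $\varphi$ forces $\varphi$ to kill the first step. So the pair is not stable.
By the Hilbert--Mumford criterion \cite{kempf}, stable pairs therefore have closed
$SL_e$-orbits. Invariants separate closed orbits. Hence $P_0$ maps injectively
to the relative Proj of the algebra of $SL_e$-invariants, graded by the degree in
$\varphi$. An algebraic space which is separated and quasi-finite over a scheme
is a scheme.

The inclusion $P_0 \subseteq P$ is a closed immersion of functors, and any
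point of $P(R)$ lies in $P_0$ modulo a nilpotent ideal. So it suffices to prove
the following: if a closed subfunctor $P_0 \subseteq S \subseteq P$ is a scheme
of finite type, then so is its first infinitesimal neighborhood in $P$.
Indeed, all infinitesimal neighborhoods of $P_0$ are then of finite type, and
$P$ is their union.

We may localize, so that $S=\Spec A$ with universal pair $\xi$. For an
$A$-module $N$, let $D(N)$ be the module of isomorphism classes of $(A',\xi')$,
where $A'$ is a square-zero extension of the $\Lambda$-algebra $A$ by $N$ and
$\xi' \in P(A')$ lifts $\xi$. These objects have no automorphisms because
$S \lra P$ is a monomorphism. By patching of flat modules, $P$ commutes with
fiber products of rings along nilpotent surjections, so $D$ is an $A$-linear
functor.

Let $I(\xi') \subseteq N$ be the ideal defining the inverse image of $S$ in
$\Spec A'$. A class is zero exactly when $I(\xi')=0$. If
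$I(\xi') \subseteq N' \subseteq N$, then $\xi'$ defines a section
$A \lra A'/N'$, and $\xi'$ descends uniquely to $A' \times_{A'/N'}A$.
Hence $D$ is left exact. It also commutes with products. Indeed, the groups
$\Ext^i(\cV,\cV \otimes N)$ which govern the liftings of the crystal commute
with products, and so do the liftings of $\varphi$. By Watts' theorem \cite{watts},
$D=\Hom_A(N_0,-)$ for some module $N_0$. The universal pair $\xi'_0$ over the
universal extension $A'_0$ is defined over a finitely generated subalgebra, so $N_0$
is finitely generated. Universality also gives $I(\xi'_0)=N_0$.

Now let $\zeta \in P(R)$ be a point whose ideal $I=I(\zeta)$ has square zero.
It defines an element of $D(I)$ with underlying ring $R \times_{R/I}A$. So it is
induced by a unique homomorphism $A'_0 \lra R$. Thus $\Spec A'_0$ is the first
infinitesimal neighborhood of $S$.
\end{proof}

The next proposition allows us to recognize arithmetic isocrystals on a curve.

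\begin{prop}\label{prop:lef}
Let $Y$ be as in Theorem \ref{thm:3}, of dimension $d \geq 2$, and let $H$ be a
smooth ample divisor. Irreducible isocrystals on $Y$ remain irreducible on $H$,
and non-isomorphic ones remain non-isomorphic.
\end{prop}

\begin{proof}
We use $H$ as polarization. Let $\cE$ be an isocrystal of rank $r$ on $Y$, and
let $\cQ$ be a quotient of $\cE|_H$ of rank $t$, with $0<t<r$. We allow logarithmic
poles along $H$. Then $\cO(-H)$ is an object with residue $1$, and $\cQ$ is a
torsion object with residue $0$. We construct subobjects
$\cE=\cE_0 \supset \cE_1 \supset \cdots$ such that
$\cE_n/\cE_{n+1}=\cQ(-nH)$ and $\cE_{n+1}/\cE_n(-H)$ has residue $0$.
Let $\cE_1$ be the kernel of $\cE \lra \cQ$. For $n \geq 1$, the sequence
$$ 0 \lra \cQ(-nH) \lra \cE_n/\cE_n(-H) \lra \cE_n/\cE_{n-1}(-H) \lra 0 $$
splits canonically, because the outer terms have residues $n$ and $0$.
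Let $\cE_{n+1}$ be the kernel of the resulting map $\cE_n \lra \cQ(-nH)$.

We have $c_1(\cE_n)=c_1(\cE)-ntH$ and
${\rm ch}_2(\cE_n)=\frac{1}{2}tn^2H^2+O(n)$. Hence
$$ \Delta(\cE_n)=-t(r-t)H^dn^2+O(n). $$
By Proposition \ref{prop:langton}(1), (S1) and (S3), $\cE_n$ is not semistable
for $n \gg 0$. A saturated destabilizing subobject has the form
$\cE' \cap \cE_n$, with $0 \neq \cE' \subsetneq \cE$ saturated. Being saturated
and stable under $t_1\partial/\partial t_1$, $\cE'$ is stable under
$\partial/\partial t_1$. So it is a subisocrystal of $\cE$ without poles.
This proves the first assertion.

For the second, suppose that $\cE=\cG \oplus \cG'$, with $\cG,\cG'$ irreducible
and non-isomorphic, and that $\cQ$ is the quotient of $\cE|_H$ by the graph of an
isomorphism $\cG|_H \cong \cG'|_H$. Then $\cE'$ is $\cG$ or $\cG'$, so
$\cE'|_H \lra \cQ$ is an isomorphism. By induction,
$\cE' \cap \cE_n=\cE'(-nH)$. Its slope is $-nH^d+O(1)$, whereas that of $\cE_n$
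is $-\frac{1}{2}nH^d+O(1)$. So it is not destabilizing for $n \gg 0$, a
contradiction.
\end{proof}

Let $Y$ be as in Theorem \ref{thm:3}, with $q$ large enough for the point $x$
to exist. Let $P_L$ be the rigid generic fiber of $P \wh{\otimes}_{W(\F_q)} O$.
By Proposition \ref{prop:langton}(2), applied to an isomorphism $\varphi$, every
isocrystal of rank $r$ underlies a point of $P_L$.

\begin{prop}\label{prop:arith}
Let $\cE$ be an isocrystal of rank $r$ on $Y$. Let $P' \subseteq P_L$ be a
closed analytic subset such that each $F^{n*}\cE$ $(n \geq 1)$ underlies a point
of $P'$. Then some point of $P'$ has an arithmetic underlying isocrystal.
\end{prop}

\begin{proof}
We may assume $d \geq 1$, and we may enlarge $\F_q$ and $O$. The sheaves
parametrized by $P_0$ form a bounded family. So there is $m_0$ such that each of
them is locally free outside the zero locus of some non-zero section of
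$\cO_Y(m_0)$. Consider the space $H^0(\cO_Y(m_0))$ and the $r$ spaces in which the
coefficients of the characteristic polynomial of the $p$-curvature lie.
Choose finitely many tangent vectors at distinct points of $Y$ such that no
non-zero element of one of these spaces vanishes on all of them. By Bertini's
theorem there is a chain $Y=Y_d \supset \dots \supset Y_1=C$, each member a
smooth ample divisor in the preceding one, with $C$ tangent to these vectors.
Then:
\begin{enumerate}
\item[(a)] each sheaf parametrized by $P_0$ is locally free at the generic point of
$C$;
\item[(b)] restriction to $C$ is injective on the spaces of coefficients.
\end{enumerate}

Take $M'$ and $\V$ for $C$ as in Proposition \ref{prop:curve}. Restricting the
universal crystal to $C$ gives a morphism $\pi: P' \lra M^{\an}$, where $P'$ is
given its reduced structure. We claim that $\pi^{-1}(M') \lra M'$ is proper.
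Let $\cV$ be the lattice attached to a point of $\pi^{-1}(M')$. By (a), it induces
a lattice at the generic point of $C$. By Lemma \ref{lem:spectral} and
Proposition \ref{prop:curve}(1), this lattice satisfies
$\rho(\Psi) \leq \epsilon':=\max(\epsilon,\delta)<1$. An injection of
$\F_q$-vector spaces is split. So by (b), the coordinates of the characteristic
polynomial of the $p$-curvature of $\cV/p\cV$ on $Y$ have absolute value
$\leq \epsilon'$. By Proposition \ref{prop:moduli}, this condition confines the
point to a quasi-compact subset of $P_L$. Hence $\pi^{-1}(M')$ is quasi-compact.
Moreover $P_L$ is partially proper, since $P_0$ is proper. This proves the
claim (see \cite{temkin} for the comparison of the notions of properness).

By Kiehl's proper mapping theorem \cite{kiehl}, $\pi(P') \cap M'$ is a closed
analytic subset of $M'$. It contains the points $[F^{n*}\cE|_C]$, $n \geq 1$,
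hence their Zariski closure $N$, and $\V(N) \subseteq N$. By Proposition
\ref{prop:curve}(3), there are $n \geq 1$ and a point of $P'$ whose isocrystal
$\cE'$ satisfies $[F^{n*}\cE'|_C]=[\cE'|_C]$. By Proposition \ref{prop:lef},
$F^{n*}\cE'$ and $\cE'$ have the same constituents on $Y$, with multiplicities.
Comparing lengths, we see that $F^{n*}$ sends each constituent of $\cE'$ to an
irreducible isocrystal. So it permutes their isomorphism classes, and $\cE'$ is
arithmetic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Suppose that $\cE$, of rank $r$, passes $\tau_1,\dots,\tau_s$ and fails $\tau$.
Then so does each $F^{n*}\cE$. By Lemma \ref{lem:closed}, the tests
$\tau_1,\dots,\tau_s$ define a closed subspace of $P_L$, and $\tau$ defines a
coherent ideal $J$. Let $P'$ be the reduced union of those irreducible components of
that subspace on which $J$ does not vanish identically. Each $F^{n*}\cE$
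underlies a point of $P'$. By Proposition \ref{prop:arith}, $P'$ has a point $y$
whose isocrystal $\cE_y$ is arithmetic. We may assume that $y$ is $L$-rational.

Let $(A,{\mathfrak m})$ be the local ring of $P'$ at $y$. The universal family
over $A/{\mathfrak m}^j$, regarded as an isocrystal with coefficients in $L$, is
an iterated extension of copies of $\cE_y$. So it is arithmetic. It passes
$\tau_1,\dots,\tau_s$, hence it passes $\tau$ by hypothesis. The morphism $u$
commutes with all endomorphisms, so it is $A$-linear. Thus
$JA \subseteq {\mathfrak m}^j$ for all $j$, that is, $JA=0$. Then $J$ vanishes on
a component of $P'$ through $y$, contrary to the definition of $P'$.
\end{proof}

To use Theorem \ref{thm:3} over $k$ we specialize, by an argument of Greenberg
\cite{greenberg}. Let $Y$ be a connected projective smooth variety over $k$ with
finitely many tests. These data, and a point of $Y$, are defined over a smooth
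$\F_p$-subalgebra $\Lambda_0 \subseteq k$, which we are free to enlarge.

\begin{prop}\label{prop:special}
For every isocrystal $\cE$ on $Y$ over $W(k)$, there are a point
$s: \Lambda_0 \lra \F_q$ and an isocrystal on $Y_s$ which passes exactly the same
tests, among the given ones, as $\cE$.
\end{prop}

\begin{proof}
Lift $\Lambda_0 \subseteq k$ to $\Lambda \lra W(k)$, with $\Lambda$ formally
smooth over $\Z_p$. By Proposition \ref{prop:langton}(2), $\cE$ underlies a
$W(k)$-point of $P$. An ideal of definition is mapped into $pW(k)$. So this
point factors through $\Spf A \lra P$ for some subring
$A=\Z_p\langle t_1,\dots,t_n\rangle/{\mathfrak p} \subseteq W(k)$.
In Lemma \ref{lem:closed} for $A$, the ideal $J$ is zero for the tests which
$\cE$ passes and non-zero for the others. It therefore suffices to find, for any
$g \notin {\mathfrak p}$, a homomorphism $A \lra W(\F_q)$ which does not kill $g$.

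The affinoid algebra $A[1/p]$ is generically smooth. So there are
$f_1,\dots,f_c \in {\mathfrak p}$, a $c \times c$ minor $D \notin {\mathfrak p}$
of their Jacobian matrix, and $g' \notin {\mathfrak p}$ with
$g'{\mathfrak p} \subseteq (f_1,\dots,f_c)$. Let $v$ be the valuation of $Dgg'$
in $W(k)$. The conditions
$$ f_i(t) \equiv 0 \bmod p^{2v+1} \quad (1 \leq i \leq c), \qquad
(Dgg')(t) \not\equiv 0 \bmod p^{v+1} $$
define a constructible set over $\F_p$ in the Witt coordinates of $t$.
It has a $k$-point, hence a point over some $\F_q$. Hensel's lemma gives
$t \in W(\F_q)^n$ with all $f_i(t)=0$ and $(gg')(t) \neq 0$. This $t$ is a zero of
${\mathfrak p}$.
\end{proof}

We recall what we need about companions. Let $Z$ be projective, smooth and
geometrically connected over a finite field. A convergent $F$-isocrystal $\cG$
with coefficients in $\ol{\Q}_p$ and a lisse $\ol{\Q}_{\ell}$-sheaf $\cG_{\ell}$
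are {\it companions} if they have the same characteristic polynomials of
Frobenius at all closed points.

\begin{enumerate}
\item[(C1)] After a constant twist, an irreducible $\cG$ is pure of weight $0$
and has an irreducible companion (\cite{abe}, \cite{ae}, \cite{ke1}).
\item[(C2)] Companions determine each other up to semisimplification
\cite[A.4.1]{abe}.
\item[(C3)] For pure companions,
$\dim H^i(Z,\cG)=\dim H^i(Z_{\ol{\F}_q},\cG_{\ell})$ for all $i$. Indeed, the
$L$-functions agree, and weights separate the cohomological degrees
(\cite{deligne1}, \cite{keweil}).
\end{enumerate}
Statements (C1) and (C2) also hold for overconvergent $F$-isocrystals on smooth
varieties which are not proper.

\begin{prop}\label{prop:descent}
Let $f: Y \lra X$ be a surjective morphism of projective smooth geometrically
connected varieties over $\F_q$ which induces an isomorphism of geometric
fundamental groups. Then every arithmetic isocrystal on $Y$ is the pullback of an
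isocrystal on $X$.
\end{prop}

\begin{proof}
Let $\cG$ be irreducible and arithmetic. After enlarging $\F_q$, it is a pure
$F$-isocrystal with an irreducible companion. By hypothesis this companion is
$f^*\cH_{\ell}$ for an irreducible lisse sheaf $\cH_{\ell}$ on $X$.

The sheaf $\cH_{\ell}$ has a companion $\cH$ on $X$. This is a special case of the
main theorem of \cite{ke2}, and it can also be seen as follows. Choose a smooth
locally closed $Y' \subseteq Y$ and a dense open $X' \subseteq X$ such that
$Y' \lra X'$ is a finite radicial surjection followed by a finite \'etale covering.
The direct image of $\cG|_{Y'}$ is a companion of the direct image of
$f^*\cH_{\ell}|_{Y'}$, which contains $\cH_{\ell}|_{X'}$. By (C1) and (C2), one of its
constituents is a companion of $\cH_{\ell}|_{X'}$. A companion on a dense open subset
of a sheaf which is lisse on $X$ extends to a companion on $X$
\cite[\S 3.3]{ke1}. This gives $\cH$. By (C2), $f^*\cH \cong \cG$.

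Next let $\cH,\cH'$ be pure $F$-isocrystals on $X$ with companions. Consider
the maps between the Ext groups of the underlying isocrystals,
\begin{equation}\label{eq:ext}
f^*: \Ext^i(\cH,\cH') \lra \Ext^i(f^*\cH,f^*\cH').
\end{equation}
They are injective for all $i$. Indeed, by Poincar\'e duality \cite{kefin}, a
non-zero class on $X$ has a cup product with some other class which equals the
class of a point. The pullback of the class of a point is non-zero, since $f$ is
surjective and $Y$ is projective. For $i \leq 1$, the corresponding
$\ell$-adic groups depend only on the fundamental group. So by (C3) the two sides of
\eqref{eq:ext} have the same dimension, and the map is bijective.

By the five lemma, \eqref{eq:ext} remains bijective for $i \leq 1$ and injective
for $i=2$ when $\cH,\cH'$ are replaced by iterated extensions of such
isocrystals. The proposition follows by induction on the length.
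\end{proof}

We need two more lemmas of a geometric nature. The first is known for
curves \cite{bp}.

\begin{lem}\label{lem:conn}
For $f$ as in Theorem \ref{thm:1}, the schemes $Y \times_X Y$ and
$Y \times_X Y \times_X Y$ are connected.
\end{lem}

\begin{proof}
We may replace $Y$ by its Stein factorization over $X$. Then $f$ is finite, and it is
universally open because $X$ is normal. It is still surjective on $\pi_1^{\et}$.
Let $R$ be the connected component of $Y \times_X Y$ containing the diagonal
$\Delta$. The second projection $R \times_Y R \lra R$ is open and closed. So each
connected component of $R \times_Y R$ meets $R \times_Y \Delta \cong R$.
Hence $R \times_Y R$ is connected, and $R$ is an equivalence relation.

Over a strict henselization of $X$, the scheme $Y$ is a disjoint union of local
schemes. Each of them surjects onto the base, and the fiber product of any two is local.
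So the $R$-equivalence classes in the fibers of $f$ form a finite \'etale covering
of $X$ onto which $Y$ surjects. This covering has degree one, because $f$ is surjective
on $\pi_1^{\et}$. Thus $R=Y \times_X Y$, and $R \times_Y R$ is the triple product.
\end{proof}

\begin{lem}\label{lem:sp}
Let $f$ be as in Theorem \ref{thm:1}. If $\Lambda_0$ is large enough, then for
each $s: \Lambda_0 \lra \F_q$ the morphism $f_s$ is surjective and induces an
isomorphism of geometric fundamental groups.
\end{lem}

\begin{proof}
Spread out $f$ to a surjective morphism of projective smooth schemes over $\Lambda_0$.
Enlarging $\Lambda_0$, we may assume that there are an open $X' \subseteq X$ meeting
all fibers and a locally closed $Y' \subseteq Y$ such that $Y' \lra X'$ is a finite
radicial surjection followed by a finite \'etale covering. Choose a complete discrete
valuation ring $R$ with algebraically closed residue field and an injection
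$\Lambda_0 \lra R$ centered at $s$. We use \cite[X]{sga1}. The specialization
maps of fundamental groups are surjective, so $f_s$ is surjective on geometric
fundamental groups.

For injectivity, take a finite \'etale covering of the special fiber of $Y_R$, and
lift it to $Y_R$. After a finite extension of $R$, its generic fiber is the
pullback of a covering $U$ of the generic fiber of $X_R$. The pullback of $U$
extends to an \'etale covering of $Y'_R$. So $U$ is unramified at the generic point of
the special fiber of $X_R$, and by purity it extends to an \'etale covering of
$X_R$. As $Y_R$ is normal, the pullback of this extension is the covering we
started with.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We use two results of Ogus \cite[4.1, 4.6]{ogus1}. A morphism of convergent
isocrystals on a connected $k$-scheme of finite type is determined by its fiber
at one point. Convergent isocrystals and their morphisms satisfy effective
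descent for proper surjections. By Lemma \ref{lem:conn}, any morphism
$f^*\cE \lra f^*\cE'$ is compatible with the descent data, since this is true on the
diagonal. So $f^*$ is fully faithful. To prove essential surjectivity we may
therefore restrict scalars and assume that $K=W(k)[1/p]$.

By \cite{dejong} there is a surjection $Z \lra Y \times_X Y$ with $Z$ projective
and smooth, possibly disconnected. Let $a,b: Z \lra Y$ be the projections, and let
$z_0$ be a point over the diagonal. Choose one point $(z_i,z'_i)$ in each
connected component of $Z \times_{Y \times_X Y}Z$. By Lemma \ref{lem:conn},
these data form a test $\tau$.

Let $\cE$ be a convergent isocrystal on $Y$. Take $\Lambda_0$ as in Lemma
\ref{lem:sp}, large enough for $\tau$ to be defined over it, and take $s$ as in
Proposition \ref{prop:special}. Pullbacks from $X_s$ pass $\tau$, since $fa=fb$.
So all arithmetic isocrystals on $Y_s$ pass $\tau$, by Proposition
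\ref{prop:descent}. By Theorem \ref{thm:3}, all isocrystals on $Y_s$ do.
Hence $\cE$ passes $\tau$.

By the choice of the $(z_i,z'_i)$, the morphism $u: a^*\cE \lra b^*\cE$ descends
to a morphism ${\rm pr}_1^*\cE \lra {\rm pr}_2^*\cE$ on $Y \times_X Y$.
It is the identity at one point of the diagonal, hence on the whole diagonal.
It satisfies the cocycle condition, because this holds on the diagonal of the
connected scheme $Y \times_X Y \times_X Y$. So it is a descent datum, and $\cE$ is the
pullback of a convergent isocrystal on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Restricting scalars, we may assume that $K=W(k)[1/p]$. Triviality on $T_j$ is a test
$\tau_j$, and triviality on $Y$ is a test $\tau$. The hypothesis on fundamental
groups passes to all specializations, because specialization maps are surjective.
By Proposition \ref{prop:special} and Theorem \ref{thm:3}, we may thus assume that
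the varieties are defined over $\F_q$ and that $\cE$ is arithmetic.

An irreducible constituent $\cG$ of $\cE$ is trivial on each $T_j$. Let
$\cG_{\ell}$ be a companion as in (C1). By (C3) for $H^0$ on $T_j$, the sheaf
$g_j^*\cG_{\ell}$ is geometrically trivial. By hypothesis, $\cG_{\ell}$ is then
geometrically trivial. By (C3) for $H^0$ on $Y$, $\cG$ is trivial.

So $\cE$ is an iterated extension of trivial isocrystals, and it remains to see that
$H^1(Y) \lra \bigoplus_j H^1(T_j)$ is injective for rational crystalline
cohomology. By hypothesis this map is injective for $\ell$-adic cohomology.
In either theory, injectivity means that the homomorphism of abelian varieties
${\rm Pic}^0(Y)_{\rm red} \lra \prod_j {\rm Pic}^0(T_j)_{\rm red}$ has finite
kernel. Hence the successive extension classes vanish, and $\cE$ is trivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abe} T. Abe, {\it Langlands correspondence for isocrystals and the
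existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).

\bibitem{ae} T. Abe and H. Esnault, {\it A Lefschetz theorem for overconvergent
isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{ay} T. Abe and H. Yu, {\it A Lefschetz fixed-point formula for moduli
of isocrystals}, arXiv:2612.37293.

\bibitem{bo} P. Berthelot and A. Ogus, {\it Notes on crystalline cohomology},
Princeton University Press, 1978.

\bibitem{bhatt} B. Bhatt, {\it Crystals and Chern classes}, arXiv:2310.00676.

\bibitem{bp} I. Biswas and A. J. Parameswaran, {\it Ramified covering maps and
stability of pulled back bundles}, Int. Math. Res. Not. (2022).

\bibitem{dejong} A. J. de Jong, {\it Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem{deligne1} P. Deligne, {\it La conjecture de Weil II},
Publ. Math. IH\'ES 52 (1980).

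\bibitem{deligne2} P. Deligne, {\it Comptage de faisceaux $l$-adiques},
Ast\'erisque 369 (2015).

\bibitem{eg} H. Esnault and M. Groechenig, {\it Cristallinity of rigid flat
connections revisited}, preprint, 2023.

\bibitem{em} H. Esnault and V. Mehta, {\it Simply connected projective manifolds
in characteristic $p>0$ have no nontrivial stratified bundles},
Invent. Math. 181 (2010).

\bibitem{es1} H. Esnault and A. Shiho, {\it Convergent isocrystals on simply
connected varieties}, Ann. Inst. Fourier 68 (2018).

\bibitem{es2} H. Esnault and A. Shiho, {\it Chern classes of crystals},
Trans. Amer. Math. Soc. 371 (2019).

\bibitem{fakhruddin} N. Fakhruddin, {\it Questions on self maps of algebraic
varieties}, J. Ramanujan Math. Soc. 18 (2003).

\bibitem{greenberg} M. J. Greenberg, {\it Rational points in Henselian discrete
valuation rings}, Publ. Math. IH\'ES 31 (1966).

\bibitem{grothendieck} A. Grothendieck, {\it Repr\'esentations lin\'eaires et
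compactification profinie des groupes discrets}, Manuscripta Math. 2 (1970).

\bibitem{sga1} A. Grothendieck, {\it Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{hochster} M. Hochster, {\it Canonical elements in local cohomology
modules and the direct summand conjecture}, J. Algebra 84 (1983).

\bibitem{hl} D. Huybrechts and M. Lehn, {\it The geometry of moduli spaces of
sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{kato} K. Kato, {\it Logarithmic structures of Fontaine--Illusie}, in
Algebraic analysis, geometry, and number theory, Johns Hopkins University
Press, 1989.

\bibitem{kefin} K. S. Kedlaya, {\it Finiteness of rigid cohomology with
coefficients}, Duke Math. J. 134 (2006).

\bibitem{keweil} K. S. Kedlaya, {\it Fourier transforms and $p$-adic `Weil II'},
Compos. Math. 142 (2006).

\bibitem{ke1} K. S. Kedlaya, {\it \'Etale and crystalline companions, I},
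\'Epijournal G\'eom. Alg\'ebrique 6 (2022), Article 20.

\bibitem{ke2} K. S. Kedlaya, {\it \'Etale and crystalline companions, II},
arXiv:2008.13053.

\bibitem{kempf} G. Kempf, {\it Instability in invariant theory},
Ann. of Math. 108 (1978).

\bibitem{kiehl} R. Kiehl, {\it Der Endlichkeitssatz f\"ur eigentliche
Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).

\bibitem{al1} A. Langer, {\it Semistable sheaves in positive characteristic},
Ann. of Math. 159 (2004).

\bibitem{al2} A. Langer, {\it Semistable modules over Lie algebroids in positive
characteristic}, Doc. Math. 19 (2014).

\bibitem{langton} S. G. Langton, {\it Valuative criteria for families of vector
bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem{malcev} A. Malcev, {\it On isomorphic matrix representations of
infinite groups}, Mat. Sbornik 8 (1940).

\bibitem{ogus1} A. Ogus, {\it $F$-isocrystals and de Rham cohomology II:
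convergent isocrystals}, Duke Math. J. 51 (1984).

\bibitem{ogus2} A. Ogus, {\it The convergent topos in characteristic $p$}, in
The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem{serre} J.-P. Serre, {\it Endomorphismes compl\`etement continus des
espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).

\bibitem{seshadri} C. S. Seshadri, {\it Geometric reductivity over arbitrary
base}, Adv. Math. 26 (1977).

\bibitem{shiho} A. Shiho, {\it A note on convergent isocrystals on simply
connected varieties}, arXiv:1411.0456.

\bibitem{simpson} C. Simpson, {\it Moduli of representations of the fundamental
group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem{sz} X. Sun and L. Zhang, {\it The \'etale fundamental group and
$F$-divided sheaves in characteristic $p>0$}, preprint, 2025.

\bibitem{temkin} M. Temkin, {\it On local properties of non-Archimedean analytic
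spaces}, Math. Ann. 318 (2000).

\bibitem{vdk} W. van der Kallen, {\it Good Grosshans filtration in a family}, in
Autour des sch\'emas en groupes III, Panor. Synth\`eses 47 (2015);
arXiv:1109.5822.

\bibitem{watts} C. E. Watts, {\it Intrinsic characterizations of some additive
functors}, Proc. Amer. Math. Soc. 11 (1960).

\end{thebibliography}

\end{document}
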